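# A Deterministic Method with Almost Linear Memory for Minimizing Lipschitz Convex Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The subgradient method minimizes a Lipschitz convex function of $n$ variables to accuracy $\varepsilon$ with almost linear memory and $O(\varepsilon^{-2})$ oracle calls. Cutting-plane methods make far fewer calls but keep a quadratic number of bits. Woodworth and Srebro asked whether any deterministic method offers a compromise. We construct one. With $L=\lceil\log_2(n/\varepsilon)\rceil$ and any integer $q\ge1$, it keeps $O(q(nL)^{1/q}nL^2)$ bits and makes $2^{O(\sqrt{qL\log(nL)})}$ calls. In the regime singled out by Woodworth and Srebro, this gives $n^{1+o(1)}$ bits and $\varepsilon^{-o(1)}$ calls, which is known to be impossible for the feasibility problem. The method recomputes its cuts from a few stored vectors. Whenever an attempt to find such vectors fails, the failure is used to store one bit, and enough of these bits run the ellipsoid method.

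## 1. Introduction

The minimization of a Lipschitz convex function over a ball is the basic problem of non-smooth optimization. In the black-box model, a method learns about the objective only through an oracle that returns a value and a subgradient at a test point. Its cost is traditionally the number of oracle calls. When the number of variables $n$ is large, the memory kept between calls matters as well.

The classical methods occupy two extremes. The subgradient method reaches accuracy $\varepsilon$ with $O(n\log(1/\varepsilon))$ bits and $O(\varepsilon^{-2})$ calls. Cutting-plane methods need only $O(n\log(1/\varepsilon))$ calls, but they retain a bundle of cuts, or a matrix summarizing it, which takes at least $n^2$ bits.

Woodworth and Srebro [17] asked what deterministic methods can achieve between these extremes. They emphasized the regime in which $n$ exceeds every power of $\log(1/\varepsilon)$ and is below every power of $1/\varepsilon$. They left open whether any improvement over $\varepsilon^{-2}$ requires quadratic memory.

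Most subsequent results are lower bounds. Marsden et al. [13] showed that the optimal number of calls requires superlinear memory, and their bound was strengthened in [4, 6, 14]. These bounds are polynomial in $n$, so they do not decide the dependence on $\varepsilon$. More is known for the *feasibility problem*, in which the oracle returns only separating hyperplanes. In the above regime, Blanchard [3] proved that a deterministic method with fewer than $n^{1+\delta}$ bits needs
$$n^{-0.01\delta}\,\varepsilon^{-2(1-\delta)/(1+1.01\delta)+o(1)}$$
calls. For that problem, the subgradient method essentially cannot be improved with almost linear memory.

The closest algorithmic result is the recursive cutting-plane method of Blanchard, Zhang and Jaillet [5]. It keeps $O((n^2/p)\log(1/\varepsilon))$ bits and makes $O((n/p)\log(1/\varepsilon))^p$ calls. If it saves a power of $n$ in memory, it beats the subgradient method only when $\varepsilon$ is exponentially small in a power of $n$. The recent accounts [14, 18] report no improvement at moderate accuracy.

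In this work we show that, throughout the regime of [17], a deterministic method can combine $n^{1+o(1)}$ bits with $\varepsilon^{-o(1)}$ calls. For $\varepsilon=n^{-s}$ and $O(n^{1+\alpha})$ bits, the number of calls drops from $n^{2s}$ to $n^{O(\sqrt{s/\alpha})}$. Convex minimization is therefore strictly easier than feasibility when memory is limited.

Our method recomputes its bundle from test points near a low-dimensional subspace. That a random subspace can expose many cuts was observed in [3] for a particular polyhedral function. We obtain a suitable subspace for every objective, without randomness, by a *compress-or-random* argument. This principle comes from space-bounded computation [7, 11]. Our contribution is a compression map built from the convex objective itself.

### 1.1. Organization

Section 2 develops the tools for working with a bundle that is not stored. Section 3 finds a subspace from which new cuts can be recomputed. Section 4 assembles the method and proves the main result, Theorem 4.3. Section 5 discusses its scope.

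### 1.2. Problem setup

Let $|\cdot|$ be the Euclidean norm, $n\ge2$ and $0<\varepsilon\le1/2$. We seek an $\varepsilon$-optimal point of
$$f^*=\min_{|x|\le1}f(x),\tag{1}$$
where $f:\mathbb R^n\to\mathbb R$ is convex and 1-Lipschitz, normalized so that $|f(0)|\le1$. Let $x^*$ be a minimizer. Logarithms are binary, and
$$L=\lceil\log(n/\varepsilon)\rceil,\qquad \nu=nL.$$

We use the model of [17]. Each test point is a function of the current memory state. The next state is a function of the current state and of the oracle's exact answer. These functions are arbitrary, so tables that do not depend on $f$ occupy no memory.

Our method uses only function values. It is therefore unaffected by the oracle's choice of subgradients, and every subroutine gives the same output when called again on the same input. Unless stated otherwise, *stored* numbers are dyadic and have $O(L)$ bits.

We remove the constraint by setting
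$$F(x)=f(x)+2\max\{|x|-1,0\}.$$
This function is convex and 3-Lipschitz. If $\Pi$ is the projection onto the unit ball, then $F(x)\ge f(\Pi x)+|x-\Pi x|$.

It suffices to solve the following *target problem*: given a stored $\tau\in[f^*,1]$, find $x$ with $F(x)\le\tau+\varepsilon/2$. Indeed, $f^*\in[-2,1]$, and we can bisect on $\tau$. We abort a run that exceeds its resource bounds, and we check its output with one call. An unsuccessful run proves $\tau<f^*$. After $O(L)$ runs we have a point with $F(x)\le f^*+\varepsilon$, and $\Pi x$ solves (1).

From now on $\tau\in[f^*,1]$ is fixed, and
$$K_t=\{x:F(x)\le\tau+t\},\qquad 0<t\le2.$$
Each $K_t$ lies in $X=\{x:|x|\le6\}$ and contains the Euclidean ball of radius $t/3$ around $x^*$. The set $K_2$ contains the unit ball.

## 2. A Bundle That Is Recomputed Instead of Stored

### 2.1. Motivation

A bundle defines a metric. If $K_t$ is reasonably round in that metric, a subgradient-type search can lower the level from $t$ to $\eta t$. The smaller set is less round, so new cuts must then be added.

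We will spend $\eta^{-O(q)}$ operations on finding a short description of these cuts. Afterwards, each of them can be recomputed with only $\nu^{O(1)}$ requests for older cuts. The first cost adds up over the stages, while the second multiplies. Balancing them produces the square root in our bound.

### 2.2. The sampling pattern

The new cuts will be taken near points $Gz$, relative to a center, where $G$ is a stored $n\times k$ matrix and $z$ ranges over a fixed set $Z$. The next lemma supplies $Z$. It implies that, for any function on $Z$ and most directions $e$, the correlation of the function with $\langle z,e\rangle$ can be recovered from a very thin slab around $e^\perp$. The damping of high Hermite coefficients used here is familiar from $K$-convexity estimates [16].

**Lemma 2.1.** *Let $p\ge2$ be an integer, let $\delta,R\in(0,1/2]$, and put $H=3(2p^2/R)^p$. There exist a power of four $k=O(\delta^{-2/p}\log(H/\delta))$, nonempty finite sets $E\subset\{\pm k^{-1/2}\}^k$ and $Z\subset\mathbb R^k$, and a function $\psi:\mathbb R\to\mathbb R$ such that:*

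*(a) $\psi(t)=t$ for $|t|>R$, and $|\psi(t)-t|\le H$ for all $t$;*

*(b) $\frac12\le\operatorname{avg}_{z\in Z}|\langle z,e\rangle|\le1$ for all $e\in E$;*

*(c) every $s:Z\to\mathbb R$ satisfies*
$$\operatorname{avg}_{e\in E}\Big(\operatorname{avg}_{z\in Z}s(z)\,\psi(\langle z,e\rangle)\Big)^2\le\delta\operatorname{avg}_{z\in Z}s(z)^2;$$

*(d) $|E|$, $|Z|$ and $\max_{z\in Z}|z|$ are at most $(H/\delta)^{O(1)}$.*

*Proof.* Let $\xi$ be a standard Gaussian variable with density $\varphi$. For $v\in[0,1)$, consider the nodes $t_i=(i+v)R/p$, where $0\le i<p$. Let $l_{i,v}$ be their Lagrange basis and $I_v$ the interpolation operator. As $i$ and $v$ vary, the nodes cover $[0,R)$ exactly once. Define
$$b(t_i)=\frac{p}{R\,\varphi(t_i)}\,\mathbb E[\xi\,l_{i,v}(\xi)],$$
let $b$ vanish elsewhere, and put $\psi(t)=t-b(t)$. We have
$$|l_{i,v}(t)|\le\big((|t|+1)p/R\big)^{p-1},\qquad \varphi(t_i)\ge\tfrac13,\qquad \mathbb E(|\xi|+1)^p\le(2p)^p.$$
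These bounds give (a). A change of variables shows that every polynomial $u$ satisfies
$$\mathbb E[\psi(\xi)u(\xi)]=\int_0^1\mathbb E[\xi\,(u-I_vu)(\xi)]\,dv.\tag{2}$$

Let $h_j$ be the orthonormal Hermite polynomials and $\hat\psi_j=\mathbb E[\psi(\xi)h_j(\xi)]$. By (2), $\hat\psi_j=0$ for $j<p$. For $j\ge p$ we use the identity $h_j^{(p)}=\big(p!\binom jp\big)^{1/2}h_{j-p}$ and Cramér's inequality $|h_j(t)|\le2e^{t^2/4}$ [1, §22.14]. The interpolation remainder formula gives
$$|(h_j-I_vh_j)(t)|\le2\binom jp^{1/2}\frac{(|t|+1)^p}{\sqrt{p!}}\,e^{(|t|+1)^2/4}.$$
Since $x^p/\sqrt{p!}\le4^pe^{x^2/32}$ for $x\ge0$, we obtain
$$|\hat\psi_j|\le c_14^p\binom jp^{1/2},\qquad c_1=2\,\mathbb E\big[|\xi|\,e^{9(|\xi|+1)^2/32}\big]<\infty.$$

Put $\mu=\frac1{32}\big(\delta/(6c_1^2)\big)^{1/p}\le\frac12$. Let $z$ be a standard Gaussian vector, and let $e,e'$ be unit vectors with $|\langle e,e'\rangle|\le\mu$. Mehler's identity yields
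$$\big|\mathbb E\,\psi(\langle z,e\rangle)\psi(\langle z,e'\rangle)\big|
=\Big|\sum_{j\ge p}\hat\psi_j^2\langle e,e'\rangle^j\Big|
\le\frac{c_1^2(16\mu)^p}{(1-\mu)^{p+1}}\le\frac\delta3.\tag{3}$$

Choose $|E|=\lceil12H^2/\delta\rceil$, and let $k$ be the least power of four with $k\ge4\mu^{-2}\ln|E|$. By Hoeffding's inequality and a union bound, there are $|E|$ vectors in $\{\pm k^{-1/2}\}^k$ with pairwise inner products at most $\mu$ in absolute value. They form $E$.

Let $Z$ consist of independent Gaussian vectors, their number being a sufficiently large constant times $|E|^2H^4/\delta^2$. Since $\mathbb E\psi(\xi)^4=O(H^4)$, the inequalities of Chebyshev and Markov show that the following hold together with positive probability:

- property (b);
- the bound $\max|z|^2\le4k|Z|$, which completes (d);
- each $\Gamma_{ee'}=\operatorname{avg}_z\psi(\langle z,e\rangle)\psi(\langle z,e'\rangle)$ is within $\delta/3$ of its expectation.

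By (3) and $\mathbb E\psi(\xi)^2\le4H^2$, every absolute row sum of the Gram matrix $\Gamma$ is at most $4H^2+\frac23\delta|E|\le\delta|E|$. Its largest eigenvalue obeys the same bound, which is (c). ∎

### 2.3. Parameters

Fix an integer $q\ge1$ with $q\log\nu\le L$, and put
$$\Theta=\sqrt{qL\log\nu},\qquad\text{so that}\quad q\log\nu\le\Theta\le L.$$
For a large absolute integer $c$, define
$$U=2^{c\lceil\log\nu\rceil},\qquad\eta=2^{-\lceil\Theta/q\rceil}.$$
Apply Lemma 2.1 with $p=28cq$, $\delta=U^{-7}$ and $R=\eta U^{-12}$. Let $\Lambda$ be the least power of two with $\Lambda\ge U^2H$, and set
$$r=\frac1{U^3\Lambda},\qquad\rho=\frac{\eta r}U,\qquad\omega=\frac1{U^2},\qquad\Delta=\frac\rho{4U^3},\qquad\gamma=\frac{\eta\rho}{2^LU^5}.$$

The levels are $t_j=2\eta^j$ for $0\le j\le J$, where $J$ is the first index with $t_J\le\varepsilon/2$. Below, $t$ always denotes one of these levels, so $\gamma\le t\rho U^{-5}$. The definitions give
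$$H,\ |E|,\ |Z|,\ \Lambda,\ \rho^{-1}\le2^{O(\Theta)},\qquad k=O(\nu^{1/q}\Theta),\qquad J=O(\Theta/\log\nu).\tag{4}$$

We choose $c$ so that $U\ge2^{10}$ and $U$ exceeds three quantities:

- the number of cuts in any bundle, which will be $O(nJ\Theta)$;
- $n\log(U/\rho)+1$;
- the tape length, in bits, of the machine in Section 3.4.

Each is bounded by a fixed polynomial in $c$ and $\nu$, whereas $U\ge\nu^c$. Hence such a $c$ exists.

### 2.4. Turning to function values

A cut must come out the same every time it is recomputed. We obtain such cuts by a finite version of lexicographic differentiation [15]. Let $\chi_1,\dots,\chi_n$ be the coordinate vectors.

**Lemma 2.2.** *Let $\gamma'\le1/(100n)$ be a power of two, and let $x$ be a stored point with $|x|\le1/\gamma'$. With $O(n\log(1/\gamma'))$ calls and additional bits, we can compute a vector $g$ with $|g|\le4$ and*
$$F(y)\ge F(x)+\langle g,y-x\rangle-\gamma',\qquad y\in X.\tag{5}$$
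*Each coordinate of $g$ has $O(\log(1/\gamma'))$ bits.*

*Proof.* Put $\zeta=\gamma'^3$, $d_i=\zeta^{2i}$ and $x^0=x$. Given $x^{i-1}$, consider the quotients
$$D_j=\frac{F(x^{i-1}+(j+1)d_i\chi_i)-F(x^{i-1}+jd_i\chi_i)}{d_i}\in[-3,3],\qquad0\le j\le1/\zeta.$$
Let $\tilde D_j$ be $D_j$ computed within $\zeta$. This requires holding one function value with $O(n\log(1/\gamma'))$ bits. Bisect the range of $j$, always keeping the half with the smaller increment of $\tilde D$. We reach an index $j\ge1$ with $\tilde D_j-\tilde D_{j-1}\le7\zeta$. Set $x^i=x^{i-1}+jd_i\chi_i$ and $g_i=\tilde D_j$. Only $j$ and $g_i$ need to be retained.

We have $|x^n-x^i|\le2\zeta d_i$ and $|x^n-x|\le2\zeta$. Let $v\in\partial F(x^n)$. Then $v_i$ lies between the backward and forward quotients at $x^n$ with step $d_i$. These differ from $D_{j-1}$ and $D_j$ by at most $12\zeta$, so $|v_i-g_i|\le20\zeta$. The subgradient inequality at $x^n$ now gives (5) with error at most
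$$12\zeta+20\zeta\sqrt n\,|y-x|\le12\gamma'^3+40\sqrt n\,\gamma'^2\le\gamma'.\qquad∎$$

We write $g(x)$ for this vector when $\gamma'=\gamma$.

### 2.5. The metric

A *bundle* is a list $a_1,\dots,a_m$, with $m<U$, that starts with $\chi_1/8,\dots,\chi_n/8$. Its members have dyadic $O(L)$-bit coordinates. They are not kept in memory, but each can be *requested*. The bundle defines
$$P=\sum_{i=1}^ma_ia_i^T,\qquad\|y\|^2=\langle y,Py\rangle,\qquad\|g\|_*^2=\langle g,P^{-1}g\rangle,\qquad\mathcal B=\{y:\|y\|\le1\}.$$

Linear systems can be solved in linear space by modular arithmetic; see [12] for a fast randomized solver. A simple deterministic version suffices here.

**Lemma 2.3.** *For a stored vector $v$, we can compute $P^{-1}v$ to any prescribed accuracy $2^{-O(L)}$ with $\nu^{O(1)}$ requests and $O(nL)$ bits.*

*Proof.* One pass through the bundle gives any entry of $P$. By scaling and Cramer's rule, it suffices to compute determinants of integer matrices with $O(L)$-bit entries. We process one coordinate of the solution at a time and round it.

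Work modulo a prime larger than $n$. Repeated multiplication of coordinate vectors by the matrix gives the traces of its first $n$ powers while holding $O(n)$ residues. Newton's identities then give the determinant. Its absolute value is at most $2^{O(nL)}$, so Chinese remaindering recovers it from $O(nL)$ primes with $O(L)$ bits each. ∎

Let $u_i$ be $\frac34P^{-1}a_i$, computed within $1/(4\sqrt U)$ in the norm $\|\cdot\|$. We call these vectors the *frame* of the bundle. Since $\|a_i\|_*\le1$ and $\sum_i\langle g,P^{-1}a_i\rangle^2=\|g\|_*^2$, we have $\|u_i\|\le1$ and $\max_i|\langle g,u_i\rangle|\ge\|g\|_*/(2\sqrt U)$. Therefore
$$\mathcal B\subset2\sqrt U\operatorname{conv}\{\pm u_i\}.\tag{6}$$

The bundle is *valid* at level $t$ if $|\langle a_i,x-x'\rangle|\le2$ for all $i$ and all $x,x'\in K_t$. It is then valid at every lower level, and $K_t$ has diameter at most $2\sqrt U\le U$ in the norm $\|\cdot\|$.

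Suppose the bundle is valid and $y+\sigma\mathcal B\subset K_t$. Then $y+(\sigma/U)(y-x^*)\in K_t$, and convexity gives
$$F(y)\le\tau+t-\frac{t\sigma}{2U}.\tag{7}$$
Combining (7) with (5), we see that the approximate cuts separate interior points exactly:
$$x\notin K_t,\quad y+\tfrac\rho8\mathcal B\subset K_t\quad\Longrightarrow\quad\langle g(x),y-x\rangle<0.\tag{8}$$

We use the classical relaxation method [2] in this metric. A *test* is a routine that either accepts a point $x$ or returns a vector $g$. A *search with radius* $\sigma\in[\rho/8,1]$ starts in $X$ and repeats the step
$$x\leftarrow x-\sigma P^{-1}g/\|g\|_*,$$
computed within $\sigma^2/(6U)$ in the norm $\|\cdot\|$, until the test accepts. It gives up if $g=0$ or after $2U^2/\sigma^2+1$ tests. All its points have Euclidean norm below $U^3/\rho$, so Lemma 2.2 applies to them.

**Lemma 2.4.** *Let $o$ be within $\|\cdot\|$-distance $U$ of the starting point. If every returned vector satisfies $\langle g,y-x\rangle<0$ for all $y\in o+\sigma\mathcal B$, then the search accepts a point.*

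*Proof.* The assumption gives $\langle g,x-o\rangle>\sigma\|g\|_*$. An exact step thus decreases $\|x-o\|^2$ by at least $\sigma^2$, and the computed step decreases it by at least $\sigma^2/2$. ∎

## 3. Compressing the Bundle

Throughout this section we fix a set $K=K_t$, a bundle valid at level $t$, and a stored center $\bar x$ with
$$\bar x+\tfrac\rho2\mathcal B\subset K.\tag{9}$$
Let $N$ be the norm whose unit ball is the Macbeath region $M=(K-\bar x)\cap(\bar x-K)$. Then
$$|y|/6\le N(y)\le2\|y\|/\rho.\tag{10}$$
Our aim is to find new cuts that improve the upper bound in (10) and have a short description.

### 3.1. Normalized cuts

**Lemma 3.1.** *For a stored $y$, we can compute with $O(nL)$ calls and bits a vector $a(y)\in U^{-3}\mathbb Z^n$ such that*
$$|\langle a(y),v\rangle|\le N(v)\ \text{ for all }v,\qquad\langle a(y),y\rangle\ge(1-\omega)N(y).$$

*Proof.* Put $a(0)=0$. For $y\ne0$, the inequality $\beta N(y)\le1$ holds exactly when both points $\bar x\pm\beta y$ lie in $K$. Bisection finds, in $O(L)$ steps, a number $\beta$ with $1<\beta N(y)\le1+\omega/4$. Fix a sign such that $x=\bar x\pm\beta y\notin K$, and put $\kappa=\langle g(x),x-\bar x\rangle+\gamma$.

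By (5), $\langle g(x),v-\bar x\rangle\le\kappa$ for all $v\in K$. By (5), (7) and (9),
$$\kappa\ge F(x)-F(\bar x)\ge\frac{t\rho}{4U}\ge\frac{4\gamma}\omega.$$
Hence $\tilde a=\pm g(x)/\kappa$ satisfies $|\langle\tilde a,v\rangle|\le N(v)$ for all $v$, and
$$\langle\tilde a,y\rangle=\frac{1-\gamma/\kappa}\beta\ge(1-\omega/2)N(y).$$
Let $a(y)$ be $(1-\omega/4)\tilde a$ rounded to $U^{-3}\mathbb Z^n$. The Euclidean rounding error is at most $\omega/24$. By (10), it changes an inner product with $v$ by at most $\omega N(v)/4$. Both claims follow. ∎

We next make the cuts piecewise constant using shifted grids, a rounding device also used in [9]. For $y\in\mathbb R^n$ and an integer $0\le i<U$, form the integers
$$n_l=\Big\lfloor\frac{\langle a_l,y\rangle}\Delta+\frac iU\Big\rfloor,\qquad1\le l\le m.$$
Let $\pi_i(y)$ be $\Delta P^{-1}\sum_ln_la_l$, computed within $\Delta$ in the norm $\|\cdot\|$. It depends on $y$ only through the $n_l$. We have $\|\pi_i(y)-y\|\le\Delta\sqrt m+\Delta\le2U\Delta$, and hence $N(\pi_i(y)-y)\le\omega$.

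Call $i$ *safe* for $y$ if every number $\langle a_l,y\rangle/\Delta+i/U$ is at distance at least $1/(2U)$ from the integers. Each $l$ excludes at most one $i$, so a safe index exists. Using the first safe index, define $\hat a(y)=a(\pi_i(y))$. Lemma 3.1 gives
$$|\langle\hat a(y),v\rangle|\le N(v)\ \text{ for all }v,\qquad\langle\hat a(y),y\rangle\ge(1-\omega)N(y)-2\omega.\tag{11}$$
Safety ensures that a small displacement leaves all the $n_l$ unchanged. Thus
$$\|y-y'\|<\frac\Delta{2U}\quad\Longrightarrow\quad\hat a(y)\in\{a(\pi_i(y')):0\le i<U\}.\tag{12}$$

### 3.2. Probing a subspace

Let $G$ be a stored $n\times k$ matrix and $e\in E$. Put $G_e=G(I-ee^T)$. The *probe* of $(G,e)$ considers the *candidates*
$$a(\pi_i(G_ez)),\qquad z\in Z,\quad0\le i<U.$$
It scans them in a fixed order, starting with $P'=P$. For each candidate $a$, it computes $\langle a,P'^{-1}a\rangle^{1/2}$ within $1/2$. If the result exceeds $3/2$, it *selects* $a$, records the index $(z,i)$, and adds $aa^T$ to $P'$. Like $P$, the matrix $P'$ is never stored.

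Each selection at least doubles $\det P'$. By (10), every candidate has $\|a\|_*\le2/\rho$. The number of selections is therefore at most
$$n\log(1+4U|Z|/\rho^2)=O(n\Theta).\tag{13}$$
Let $\|\cdot\|'$ be the norm of the final $P'$. Every candidate has dual norm $\|a\|_*'\le2$.

The probe *succeeds* if $\langle a(u),u\rangle\le\Lambda$ for every vector $u$ in the frame of the enlarged bundle. In that case $N(u)\le2\Lambda$ for all such $u$, and (6) gives
$$N(y)\le4\sqrt U\Lambda\,\|y\|',\qquad y\in\mathbb R^n.\tag{14}$$

Otherwise the probe *fails*. It takes the first $u$ violating the condition and multiplies it by a power of two, obtaining a vector $w$ with $\langle a(u),w\rangle\in(\frac14,\frac12]$. Then $\|w\|\le\|w\|'\le1/(2\Lambda)$, and so
$$\tfrac14\le N(w)\le1,\qquad\|w\|\le\frac1\Lambda,\qquad|\langle a,w\rangle|\le\frac1\Lambda\ \text{ for every candidate }a.\tag{15}$$

The outcome of the probe, including $w=w(G,e)$, depends on $G$ only through $G_e$.

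### 3.3. Storing bits in failed probes

When the probe of $(G,e)$ fails, define
$$S(G,e)=\operatorname{avg}_{z\in Z}\langle\hat a(Gz),w(G,e)\rangle\,\langle z,e\rangle.$$
We say that $e$ is *marked* in $G$ if the probe fails and $S(G,e)$, computed within $\omega$, is at least $3\omega$.

**Lemma 3.2.** *If $\|Ge\|\le U^3/\Lambda$ for all $e\in E$, then at most $|E|/U^2$ directions are marked in $G$.*

*Proof.* Put $v_e=\operatorname{avg}_z\hat a(Gz)\,\psi(\langle z,e\rangle)$. Let $e$ be marked and $w=w(G,e)$. If $|\langle z,e\rangle|\le R$, then
$$\|Gz-G_ez\|\le\frac{RU^3}\Lambda=\frac\eta{U^9\Lambda}<\frac\eta{8U^8\Lambda}=\frac\Delta{2U}.$$
For these $z$, (12) shows that $\hat a(Gz)$ is a candidate. Lemma 2.1(a) and (15) now give
$$\langle v_e,w\rangle\ge S(G,e)-H/\Lambda\ge2\omega-\omega=\omega.$$

By John's theorem [10], there is a Euclidean norm $|\cdot|_0$ with $|y|_0\le N(y)\le\sqrt n\,|y|_0$. In its dual norm, every $\hat a(Gz)$ has length at most $\sqrt n$, by (11). Since $N(w)\le1$, the vector $v_e$ has length at least $\omega$ whenever $e$ is marked.

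Apply Lemma 2.1(c) to each coordinate of $z\mapsto\hat a(Gz)$ in an orthonormal basis for this dual norm, and sum. The average squared length of $v_e$ is at most $\delta n$. The fraction of marked directions is thus at most $\delta n/\omega^2\le U^{-2}$. ∎

Marked directions are rare, yet a failed probe lets us mark its own direction. That direction can then be named with fewer bits.

**Proposition 3.3.** *A stack of up to $U$ bits can be represented by its height and one stored pair $(G,e)$. A push either stores the bit or returns a pair whose probe succeeds. A pop returns the last stored bit and restores the preceding pair exactly.*

*Proof.* Define the seminorm $\Phi(G)=\operatorname{avg}_zN(Gz)$. The empty stack has $G=0$ and any fixed $e$. At height $\ell$ we maintain
$$\Phi(G)\le4\ell,\qquad\|Ge'\|\le64U\ell/\Lambda\quad\text{for all }e'\in E.\tag{16}$$
Let $\tilde\Phi(G)$ be $\operatorname{avg}_z\langle\hat a(Gz),Gz\rangle$, computed within $1/8$. By (11), $|\tilde\Phi(G)-\Phi(G)|\le1/4$ whenever $\Phi(G)\le4U$.

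*Push.* Let $\ell<U$. If the probe of $(G,e)$ succeeds, return this pair. Otherwise take $w=w(G,e)$ and examine
$$G^\lambda=G+\lambda we^T,\qquad\lambda=1,2,\dots,$$
stopping as soon as $\tilde\Phi(G^\lambda)\ge\tilde\Phi(G)+2$.

Lemma 2.1(b) and (15) give $\frac18\le\Phi(we^T)\le1$. By induction on $\lambda$, a matrix at which we continue has $\Phi\le\Phi(G)+5/2$, and the next one has $\Phi\le\Phi(G)+7/2\le4U$. Hence
$$\lambda/8\le\Phi(G^\lambda)+\Phi(G)\le8U.$$
We therefore stop at some $\lambda\le64U$, and $G^\lambda$ satisfies (16) at height $\ell+1$.

Since $(G^\lambda)_e=G_e$, the probe of $(G^\lambda,e)$ fails with the same $w$. By (11) and the stopping rule,
$$\begin{aligned}\Phi(G)&\ge\operatorname{avg}_z\langle\hat a(G^\lambda z),Gz\rangle\\&=\operatorname{avg}_z\langle\hat a(G^\lambda z),G^\lambda z\rangle-\lambda S(G^\lambda,e)\\&\ge\Phi(G)+1-\lambda S(G^\lambda,e).\end{aligned}$$
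Thus $S(G^\lambda,e)\ge1/(64U)\ge4\omega$, and $e$ is marked in $G^\lambda$.

Scan $E$ to find the rank of $e$ among the directions marked in $G^\lambda$. By Lemma 3.2, the triple consisting of this rank, $\lambda$ and the new bit takes at most
$$\frac{|E|}{U^2}\cdot64U\cdot2\le|E|$$
values. Encode it as an element $e^+\in E$ by a fixed injection. The new pair is $(G^\lambda,e^+)$.

*Pop.* Decode the triple from $e^+$. Scan the directions marked in $G^\lambda$ to recover $e$ from its rank. Recompute $w=w(G^\lambda,e)$ and subtract $\lambda we^T$.

All the vectors $w$ and $e$ lie on a fixed dyadic grid of mesh $2^{-O(L)}$. The updates are therefore exact, and the entries of $G$ always have $O(L)$ bits. ∎

### 3.4. Using the stored bits

**Proposition 3.4.** *With two stacks, $\nu^{O(1)}$ stack operations and $\nu^{O(1)}$ further calls, we can either solve the target problem or find a pair whose probe succeeds.*

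*Proof.* We use the central-cut ellipsoid method [8, Theorem 3.2.1]. It is a deterministic Turing machine that receives a volume bound and a separation oracle for a closed convex set inside a known ball. In oracle-polynomial time, it finds either a point accepted by the oracle or an enclosing ellipsoid that meets the volume bound.

Apply it to the Euclidean ball $C$ of radius $\gamma_0=2^{-L-7}$ around $x^*$. Take the known ball to have radius 2, and the volume bound to be $(\gamma_0/n)^n<\operatorname{vol}C$.

We answer its queries as follows. A query $y$ with $|y|>2$ is separated from $C$ by $y$ itself. Otherwise the machine rounds $y$ to a point $x$ with $O(L)$-bit coordinates and $|x-y|\le\gamma_0$. If $F(x)\le\tau+\varepsilon/2$, we stop. If not, Lemma 2.2 with $\gamma'=\gamma_0$ provides $g$ such that every $v\in C$ satisfies
$$\langle g,v-y\rangle\le F(v)-F(x)+5\gamma_0<8\gamma_0-\varepsilon/2<0.$$

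The oracle never accepts, and no enclosing ellipsoid meets the volume bound. We must therefore stop within $\nu^{O(1)}$ machine steps. This polynomial does not depend on $c$.

Keep the parts of the tape to the left and to the right of the head in two stacks from Proposition 3.3. They are large enough by the choice of $U$. Either the simulation ends and solves the target problem, or some push returns a pair whose probe succeeds. ∎

## 4. A Method with Almost Linear Memory

### 4.1. Building the method

Each stage lowers the level, finds a center, and extends the bundle. Two searches connect these steps.

The *centering search* has radius $\sigma=\eta r/4$. Its test accepts $x$ if $x\pm\sigma u_i\in K$ for all frame vectors $u_i$. Otherwise it returns the cut $g(\cdot)$ at an offending point.

A selected cut is bounded on $M$, but it may be large on $K-\bar x$ if the center is poorly placed. For each selected cut $a$, and also for $-a$, we therefore run a *width search* with radius $\rho/8$. Its test returns $g(x)$ if $x\notin K$. For $x\in K$, it returns $-a$ if $\langle a,x-\bar x\rangle<U^2$, and accepts otherwise.

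Both searches start at $\bar x$. If a width search accepts a point $y$, we move the center:
$$\bar x\leftarrow\bar x+\theta(y-\bar x),\qquad\theta=\frac1{8U}.\tag{17}$$
The result is rounded to a fixed dyadic grid, with error at most $\theta\rho/2$ in the norm $\|\cdot\|$.

**Algorithm 1. A deterministic method for the target problem**

1. Start with the bundle $\chi_1/8,\dots,\chi_n/8$ and $\bar x=0$.
2. For $j=1,\dots,J$:
   - (a) Set $K=K_{t_j}$, and replace $\bar x$ by the output of the centering search.
   - (b) Run Proposition 3.4 with empty stacks. If it solves the target problem, stop. Otherwise obtain $(G,e)$ and the indices of the selected cuts.
   - (c) Run the width searches. If one of them accepts a point, apply (17) and return to (b).
   - (d) Append $a/(4U^2)$ to the bundle for every selected cut $a$. To do so, store only the *record* consisting of $\bar x$, $G$, $e$ and the selected indices.
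3. Return $\bar x$.

### 4.2. Convergence analysis

We first show that the center cannot move too often.

**Lemma 4.1.** *If $\bar x+\rho\mathcal B\subset K$ after step (a), then the stage moves the center at most $n\log(U/\rho)$ times, and (9) holds throughout.*

*Proof.* Consider a move made while (9) holds. The accepted point satisfies $y\in K$ and $N(y-\bar x)\ge U^2$. The new center is $\bar x^+=\bar x+\theta(y-\bar x)+\theta v_0$, where $v_0\in M$ accounts for the rounding. For $v\in M$ and $|\beta|\le\theta$,
$$\bar x^++(1-3\theta)v+\beta(y-\bar x)=(1-3\theta)(\bar x+v)+\theta(\bar x+v_0)+(\theta+\beta)y+(\theta-\beta)\bar x.$$
The right-hand side lies in $K$. The new Macbeath region therefore satisfies
$$M^+\supset(1-3\theta)M+[-\theta,\theta](y-\bar x).\tag{18}$$

Every chord of $(1-3\theta)M$ parallel to $y-\bar x$ has length at most $2|y-\bar x|/U^2$. The segment in (18) lengthens each such chord by $2\theta|y-\bar x|$. Hence
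$$\operatorname{vol}M^+\ge(1-3\theta)^n(1+\theta U^2)\operatorname{vol}M\ge2\operatorname{vol}M.$$

Since $(1-3\theta)^U\ge1/2$, (18) preserves (9) during the first $U$ moves. Initially $M\supset\rho\mathcal B$, and always $M\subset U\mathcal B$. There are thus at most $n\log(U/\rho)<U-1$ moves. ∎

**Proposition 4.2.** *Algorithm 1 solves the target problem.*

*Proof.* We show that, unless the algorithm has already stopped with a solution, after stage $j$ the bundle is valid at level $t_j$ and
$$\bar x+r\mathcal B\subset K_{t_j}.\tag{19}$$
For $j=0$, this holds because $K_2$ lies between the unit ball and $X$, and $r\le1/8$.

Assume the claim for $j-1$, and put $o=x^*+\eta(\bar x-x^*)$. Convexity gives $o+\eta r\mathcal B\subset K$. Suppose the centering test rejects $x$ because $x+\sigma u\notin K$, where $u=\pm u_i$. For any $y\in o+\sigma\mathcal B$, we can apply (8) to $x+\sigma u$ and $y+\sigma u$. This shows that the returned vector satisfies $\langle g,y-x\rangle<0$. By Lemma 2.4, the search accepts a point. By (6), $K$ contains the $\|\cdot\|$-ball of radius $\sigma/(2\sqrt U)\ge\rho$ around that point.

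Lemma 4.1 now shows that Section 3 applies at every execution of step (b), and that step (d) is reached. By (13), all bundles have $O(nJ\Theta)<U$ members, as required.

At step (d), every selected cut satisfies
$$|\langle a,x-\bar x\rangle|\le4U^2,\qquad x\in K.\tag{20}$$
To see this, suppose that $\langle a,x-\bar x\rangle>4U^2$ for some $x\in K$, and put $o'=(x+\bar x)/2$. By (9), $o'+\frac\rho4\mathcal B\subset K$. On $o'+\frac\rho8\mathcal B$ we have $\langle a,y-\bar x\rangle>2U^2-\frac14$. By (8) and Lemma 2.4, the width search would have accepted a point. The same argument applies to $-a$.

By (20), the extended bundle is valid. Its norm $\|\cdot\|_{\rm new}$ satisfies $\|\cdot\|'\le4U^2\|\cdot\|_{\rm new}$. Hence (14) gives
$$N(y)\le16U^{5/2}\Lambda\,\|y\|_{\rm new}\le\|y\|_{\rm new}/r,$$
which proves (19). After the last stage, $F(\bar x)\le\tau+t_J\le\tau+\varepsilon/2$. ∎

### 4.3. Bundle overhead

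It remains to account for the cost of recomputing the cuts.

**Theorem 4.3.** *For every integer $q\ge1$, a deterministic method finds an $\varepsilon$-optimal point of (1) using*
$$O\big(q\,\nu^{1/q}\,nL^2\big)\ \text{bits of memory}\qquad\text{and}\qquad2^{O(\sqrt{qL\log\nu})}\ \text{oracle calls},$$
*where $L=\lceil\log(n/\varepsilon)\rceil$, $\nu=nL$, and the constants are absolute.*

*Proof.* If $q\log\nu>L$, the subgradient method already meets both bounds [17, Appendix A]. Otherwise we use Algorithm 1 within the bisection of Section 1.2.

*Oracle calls.* A cut added at stage $j$ equals $a(\pi_i(G_ez))/(4U^2)$. Here $\pi_i$ uses only cuts from earlier stages, and $a(\cdot)$ uses only $t_j$, the recorded center and the oracle. By Lemmas 2.3 and 3.1, recomputing the cut takes $\nu^{O(1)}$ calls and $\nu^{O(1)}$ requests for earlier cuts. By induction and (4), any request costs
$$\nu^{O(J)}=2^{O(\Theta)}$$
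calls. Candidates are recomputed in the same way.

A probe scans $U|Z|$ candidates. A stack operation performs $O(|E|)$ probes and $O(|E|+U)$ averages over $Z$. A search performs $O(U^2/\rho^2)$ tests. Each stage contains $\nu^{O(1)}$ stack operations and searches. By (4), all these factors are $2^{O(\Theta)}$, as are the number of stages and the number of values of $\tau$.

*Memory.* A record takes $O(nkL)$ bits for $\bar x$, $G$ and $e$. It also holds $O(n\Theta)$ indices of $O(\Theta)$ bits each. Its size is thus $O(\nu^{1/q}n\Theta L)$. Since $J\Theta=O(qL)$, all the records together take $O(q\nu^{1/q}nL^2)$ bits.

The two stacks and the current probe take the space of a constant number of records. Scans and averages need only counters and running sums. Points such as $Gz$ are functions of stored data and need not be stored themselves. Requests are nested to depth $O(J)$ and use $O(nL)$ bits at each depth, which adds $O(nL^2)$ bits. ∎

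**Corollary 4.4.** *Problem (1) can be solved deterministically with the following resources.*

1. *For fixed $\alpha\in(0,1]$ and $s\ge1$, with $\varepsilon=n^{-s}$ and $n$ large: $O(n^{1+\alpha})$ bits and $n^{O(\sqrt{s/\alpha})}$ calls.*
2. *If $n\to\infty$ with $\log(1/\varepsilon)=n^{o(1)}$ and $n=\varepsilon^{-o(1)}$: $n^{1+o(1)}$ bits and $\varepsilon^{-o(1)}$ calls.*
3. *For all $n$ and $\varepsilon$: $O(nL^2\log\nu)$ bits and $\nu^{O(\sqrt L)}$ calls.*

*Proof.* Take $q=\lceil2/\alpha\rceil$, $q=\lceil\sqrt{L/\log\nu}\,\rceil$ and $q=\lceil\log\nu\rceil$, respectively. In the second case, $q\to\infty$, $q\log\nu=o(L)$ and $L\sim\log(1/\varepsilon)$. ∎

## 5. Discussion

We have shown that quadratic memory is not needed to improve on the subgradient method. In the regime of Woodworth and Srebro, $n^{1+o(1)}$ bits remove the polynomial dependence on $1/\varepsilon$ altogether, and no randomness is required.

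The result also shows that the feasibility lower bound of [3] does not extend to convex minimization. Function values serve our method in two ways that a separation oracle does not. They provide nested level sets, so an interior point is always available. They also give reproducible cuts that nearly support the level set, which lets a push create a mark while increasing $\Phi$ by only a constant.

We have not determined the whole trade-off. In particular, Question 2 of [17], which asks for *polynomially* many calls with nearly linear memory, is not settled here. Our bound comes from two costs: the exhaustive scans of $E$ and $Z$, and the nesting of requests across stages. The method is also theoretical. Its exponents contain large constants, and it relies on the exact function values and the free computation between calls that the model allows.
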